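\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{result}{Theorem}
\renewcommand{\theresult}{\Alph{result}}
\newtheorem*{problem*}{Problem}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\Gen}{\mathcal{S}}
\newcommand{\G}{\Gamma}
\newcommand{\di}{\mathrm{d}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\ft}{\mathfrak{t}}
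\newcommand{\fz}{\mathfrak{z}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ind}{Ind}
\newcommand{\norm}[1]{\lVert#1\rVert}

\title[Local rigidity for irreducible lattices]{Local rigidity for affine actions of irreducible lattices in products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study smooth perturbations of affine actions on compact homogeneous spaces by an irreducible lattice $\G$ in a product of at least two non-compact simple Lie groups. The factors may have real rank one and $\G$ need not be cocompact, so the Hilbert modular groups are included. We show that every such action without rank-one factors is $C^\infty$ locally rigid. In particular, this holds for all affine actions of $\G$ on tori and nilmanifolds. Fisher and Margulis proved local rigidity when every simple factor has real rank at least two, and Fisher raised the problem for general irreducible lattices in products, where property (T) may fail. Our results solve that problem for affine actions.
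\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article concerns a problem of D. Fisher \cite[\S6]{Fis07} on the local rigidity of lattice actions. An irreducible lattice in a product of simple Lie groups, such as
\[
\SL(2,\ZZ[\sqrt2])\subset\SL(2,\RR)\times\SL(2,\RR),
\]
is arithmetic and superrigid, just like a lattice in a simple group of higher rank. One expects its algebraic actions on compact manifolds to be equally rigid, apart from those that come from a single rank-one group. However, the general local rigidity theorem for higher-rank lattices depends on property (T), which these lattices need not have.

The existing results cover isometric actions, and actions with enough hyperbolicity under additional assumptions. We treat all affine actions without rank-one factors.

\subsection{Historical context and problem statement}

Zimmer proposed the study of local rigidity of lattice actions as a non-linear counterpart to the theorems of Selberg and Weil. Hyperbolic actions were studied by Hurder \cite{Hur92}, Katok and Lewis \cite{KL91}, Katok and Spatzier \cite{KS97}, and Margulis and Qian \cite{MQ01}, among others. Fisher and Margulis \cite{FM09} removed all hyperbolicity assumptions. They showed that if every simple factor of $G$ has real rank at least two, then every affine (and even quasi-affine) action of $G$, or of a lattice in $G$, is locally rigid.

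When $G$ has factors of rank one, there is an obstruction. Let an irreducible lattice $\G\subset\SL(2,\RR)^2$ act on a compact quotient $\mathrm{PSL}(2,\RR)/\Lambda$ through its first projection. Moving $\Lambda$ in Teichm\"uller space deforms the action. Since the projection of $\G$ is dense, a conjugacy between two of these actions intertwines the transitive actions of $\SL(2,\RR)$, and forces the two surface groups to be conjugate. So the action is not locally rigid. We call a quotient of this kind a \emph{rank-one factor} (see Section \ref{definitions}). Fisher's survey \cite[\S6]{Fis07} formulates a general conjecture on local rigidity for irreducible lattices in products. For affine actions, and in our terminology, the question is the following.

\begin{problem*}
Let $\G$ be an irreducible lattice in a product of at least two non-compact simple Lie groups. Is every affine action of $\G$ without rank-one factors locally rigid?
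\end{problem*}

Two earlier results come closest. Fisher \cite{Fis04} treated \emph{isometric} actions of irreducible lattices, by a cohomological criterion based on Hamilton's implicit function theorem. H. Lee \cite{Lee20} treated \emph{weakly hyperbolic} affine actions, for perturbations that are assumed to preserve a fully supported measure satisfying an irreducibility condition. Some special cases can also be approached through higher-rank abelian subgroups, whose algebraic actions have a well-developed rigidity theory \cite{KS97,DK10,VW19}.

Our starting point is the way F. Ram\'irez \cite{Ram11} computes cohomology for the diagonal action on $\SL(2,\RR)^d/\G$. In a tensor product, he fixes one coordinate at a time and solves the resulting smaller equations. The obstruction to doing so is a vector invariant under another factor, and therefore vanishes; this is his version of the \emph{higher-rank trick} of Katok and Spatzier \cite{KS94}. A spectral gap for each separate factor then makes all estimates uniform. We apply this scheme to the linearized conjugacy equation for a lattice action, where it takes the place of property (T).

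\subsection{Statements of results}

Throughout, $G=G_1\times\dots\times G_d$ with $d\geq2$, and each $G_i$ is the non-compact group of real points of a simply connected, almost $\RR$-simple algebraic group. Lattices in other linear forms of $G$ are covered by passing to their preimages. We write $G_i'=\prod_{j\neq i}G_j$, and call a lattice $\G\subset G$ \emph{irreducible} if $G_i\G$ is dense in $G$ for every $i$.

\begin{theorem}\label{one}
Let $\G\subset G$ be an irreducible lattice, and let $\rho$ be an affine action of $\G$ on a compact homogeneous space $M=H/\Lambda$. If $\rho$ has no rank-one factor, then it is locally rigid. So is the induced action on $K\backslash M$, for any compact group $K$ of affine maps that acts freely and commutes with $\rho$.
\end{theorem}

\begin{remark*}
If $H$ is solvable, there are no rank-one factors. Thus \emph{every} affine action of $\G$ on a torus, nilmanifold or solvmanifold is locally rigid. Another example is the action of $\SL(2,\ZZ[\sqrt2])$ on a compact quotient of $\SL(n,\RR)$, $n\geq4$, through a block-diagonal copy of $\SL(2,\RR)^2$. This action is neither isometric nor weakly hyperbolic. The perturbations in Theorem \ref{one} are not assumed to preserve any measure.
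\end{remark*}

We also obtain the corresponding statement for the ambient group, for instance for $\SL(2,\RR)^d$.

\begin{theorem}\label{two}
Suppose that $G$ contains an irreducible lattice $\G$. An affine action of $G$ on $H/\Lambda$ is locally rigid if its restriction to $\G$ has no rank-one factor.
\end{theorem}

\subsection{A note on other cases}

Quasi-affine actions are skew products over affine actions, defined by arbitrary smooth cocycles into compact groups. We do not treat these, because our proof of the spectral gap uses the homogeneous structure. Also, the example above shows that rank-one factors cannot be allowed in Theorem \ref{one}, but we do not claim that every action with such a factor can be deformed.

\subsection{Definitions}\label{definitions}

Let $H$ be a connected Lie group, which we may take to be simply connected, and let $\Lambda\subset H$ be a cocompact lattice. A diffeomorphism of $M=H/\Lambda$ is \emph{affine} if it is the composition of a left translation with an automorphism of $H$ preserving $\Lambda$. The right-invariant vector fields form a Lie algebra $\fh$ that trivializes $TM$. Affine maps preserve $\fh$ and the Haar probability measure. An affine action $\rho$ of $\G$ therefore has a \emph{linear part} $\sigma:\G\to\Aut(\fh)=\Aut(H)$, with
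\[
\rho(\gamma)(hx)=\sigma(\gamma)(h)\,\rho(\gamma)(x).
\]
If $\pi$ denotes the unitary representation of $\G$ on $L^2(M)$, then $\gamma$ acts on vector fields by $\gamma_*=\pi(\gamma)\otimes\sigma(\gamma)$.

We say that $\rho$ has a \emph{rank-one factor} if there is a surjection of $H$ onto a center-free semisimple group $J$, carrying $\Lambda$ to a lattice $\Delta$, such that the action of a finite-index subgroup of $\G$ descends to $J/\Delta$ and is given there by the left translations
\[
\phi(\gamma_i)\,\kappa(\gamma).
\]
Here $\gamma_i$ is the projection of $\gamma$ to a factor $G_i$ locally isomorphic to $\SO(n,1)$ or $\SU(n,1)$, the continuous homomorphism $\phi:G_i\to J$ is non-trivial, and $\kappa$ is a homomorphism into a compact subgroup centralizing $\phi(G_i)$. These $G_i$ are exactly the factors without property (T).

A smooth action $\rho$ is \emph{locally rigid} if, for some $k$, every $C^\infty$ action $\rho'$ that is sufficiently $C^k$-close to $\rho$ on a fixed compact generating set is conjugate to $\rho$ by a $C^\infty$ diffeomorphism, which can be chosen to tend to the identity in $C^\infty$ as $\rho'$ tends to $\rho$ in $C^\infty$. Our proofs give $k=2\dim M+8$.

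\section{Main results}

The proof has three parts: solving the linearized equation in $L^2$, verifying the spectral hypothesis needed for this, and passing from $L^2$ to smooth conjugacies.

A group $T$ has a \emph{spectral gap} on a unitary representation $U$ if the orthogonal complement of the space $U^T$ of invariant vectors has no almost invariant vectors. We consider two conditions on a unitary representation $U$ of $G$:
\begin{enumerate}
\item[(a)] every $G_i$ has a spectral gap on $U$;
\item[(b)] $U^{G_i'}=U^G$ whenever $G_i$ does not have property (T).
\end{enumerate}
Both pass to subrepresentations. We fix a non-principal ultrafilter $\UU$ on the natural numbers, and write $\HH_\UU$ for the ultrapower of a Hilbert space $\HH$. Vanishing of cohomology in an ultrapower is a way of recording uniform estimates; see Lemma \ref{ultra}.

\begin{result}[First cohomology]\label{a}
Let $\G\subset G$ be an irreducible lattice, and let $\HH$ be a unitary representation of $\G$ such that $\Ind_\G^G\HH$ satisfies \textup{(a)} and \textup{(b)}. Then
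\[
H^1(\G,\HH_\UU\otimes F)=0
\]
for every finite-dimensional representation $F$ of $G$.
\end{result}

\begin{remark*}
For trivial $F$ this is close to results of Shalom \cite{Sha00}. For non-trivial $F$ and non-cocompact $\G$, the induced cocycles are not known a priori to be square-integrable, so we run the higher-rank trick in a space of measurable functions.
\end{remark*}

To state the next result, let $\Sigma$ be a lattice in a connected Lie group $L$, and let $R$ be the largest closed amenable normal subgroup of $L$. Then $L/R$ is semisimple, with trivial center and no compact factors. By theorems of Auslander, Mostow and Wang, the image of $\Sigma$ in $L/R$ is a lattice and $R/(R\cap\Sigma)$ is compact; see \cite[Chapters III, V, VIII]{Rag72}. There is a decomposition $L/R=\prod J_a$ such that the image of $\Sigma$ is commensurable with a product of irreducible lattices $\Delta_a\subset J_a$. We call the groups $J_a$ the \emph{blocks} of $L/\Sigma$.

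\begin{result}[Spectral gap]\label{b}
Let $G$ act on $L/\Sigma$ through a continuous homomorphism $G\to L$. Suppose there is no block $J$ for which the induced map $G\to J$ is non-trivial and factors through a single $G_i$ without property \textup{(T)}. Then $L^2(L/\Sigma)$ satisfies \textup{(a)} and \textup{(b)}.
\end{result}

The last result does not involve lattices in $G$.

\begin{result}[From cohomology to conjugacy]\label{c}
Let $\rho$ be an affine action of a finitely generated group $\G$ on $M=H/\Lambda$, such that the Zariski closure of $\sigma(\G)$ has semisimple (possibly trivial) identity component. If
\[
H^1(\G,L^2(M)_\UU\otimes\fh)=0,
\]
then $\rho$ is locally rigid. So are its quotients by compact groups $K$ as in Theorem \ref{one}.
\end{result}

\begin{remark*}
Criteria of this kind go back to Fisher \cite{Fis04}. The point of Theorem \ref{c} is that its hypothesis concerns only $L^2$. The Sobolev estimates are a consequence, and they lose no derivatives.
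\end{remark*}

Theorem \ref{one} is obtained in Section \ref{final} by applying Theorem \ref{b} to a suspension of $\rho$, and then Theorems \ref{a} and \ref{c}.

\section{Lattices and unitary representations}

Here we collect the known results that we use. Apart from ultrapowers, all Hilbert spaces are separable. A \emph{simple group} is a connected, non-compact Lie group with simple Lie algebra; its center may be infinite.

\subsection{Arithmetic groups}

\begin{theorem}[Margulis {\cite[Chapters VIII and IX]{Mar91}}]\label{margulis}
Let $\G\subset G$ be an irreducible lattice.
\begin{enumerate}
\item There are a number field $k$, with ring of integers $\mathcal O$, and a simply connected, absolutely almost simple $k$-group $\mathbf G$, such that $\widehat G:=\mathbf G(k\otimes\RR)=G\times G_c$ with $G_c$ compact, and $\G$ is commensurable with the projection of $\mathbf G(\mathcal O)$.
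\item Every finite-dimensional real representation of $\G$ agrees on a finite-index subgroup with a rational representation of $\widehat G$.
\item Every finite-index subgroup of the preimage of $\G$ in the universal cover of $G$ has finite abelianization.
\end{enumerate}
\end{theorem}

In (2), a finite-index subgroup of $\G$ is viewed as a lattice in $\widehat G$, where it is Zariski dense. For (3), see \S IX.6 of \cite{Mar91}.

\begin{theorem}[Clozel \cite{Clo03}]\label{clozel}
No $G_i$ has almost invariant vectors in the space $L^2_0(\widehat G/\mathbf G(\mathcal O))$ of functions of mean zero.
\end{theorem}

Let $r(x)$ be the distance from $x\in G$ to the identity in a left-invariant Riemannian metric. By Lubotzky, Mozes and Raghunathan \cite{LMR00}, word length in $\G$ satisfies $|\gamma|\leq C(1+r(\gamma))$. The complement of a ball in $\G\backslash G$ has volume exponentially small in the radius \cite{KM99}, so there is a Borel fundamental domain $\mathcal D$ on which $r$ is square-integrable. Writing $x\in\gamma(x)\mathcal D$, we get, as in \cite[\S2]{Sha00},
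\begin{equation}\label{length}
|\gamma(xg)|\leq C\,(1+r(x)+r(g))\qquad(x\in\mathcal D,\ g\in G),
\end{equation}
provided each point of $\mathcal D$ is chosen to minimize $r$ in its $\G$-orbit.

\subsection{Spectral gaps}\label{gaps}

On a simple group $T$, fix a probability measure $\mu=\nu*\nu$, where $\nu$ is symmetric and has a continuous, compactly supported density that is positive at the identity. In a unitary representation, $\mu$ acts as a positive contraction, and unit vectors $v_n$ are asymptotically invariant if and only if $\mu v_n-v_n\to0$. So $T$ has a spectral gap exactly when the spectrum of $\mu$ misses some interval $(1-\epsilon,1)$. In particular, if a direct integral has almost $T$-invariant vectors, then there are asymptotically invariant unit vectors in a sequence of its integrands. For these facts, and for weak containment, see \cite{BHV08}.

\begin{theorem}[Cowling \cite{Cow79}, Moore \cite{Moo87}]\label{cowling}
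If a unitary representation of a simple group with finite center has no almost invariant vectors, then some tensor power of it is tempered, that is, weakly contained in the regular representation.
\end{theorem}

We say that $T$ has a \emph{stable gap} on $U$ if $(U^T)^\perp\otimes\theta$ has no almost invariant vectors for any unitary representation $\theta$ of $T$. This property passes to subrepresentations, multiples and finite sums. It always holds if $T$ has property (T), since $(U^T)^\perp$ has no finite-dimensional subrepresentation. By Theorem \ref{cowling}, it follows from a spectral gap when the center of $T$ acts through a finite group.

For factors with property (T) we also need the following.

\begin{theorem}[Fisher--Hitchman \cite{FH12}]\label{fh}
If $G_i$ has property \textup{(T)}, then the continuous cohomology $H^1(G_i,U\otimes F)$ vanishes for every unitary representation $U$ and finite-dimensional representation $F$ of $G_i$.
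\end{theorem}

\subsection{Invariant vectors and measures}\label{mautner}

Let $T$ be a simple subgroup of a connected Lie group $L$. Since $\fl=\fl^T\oplus[\ft,\fl]$, the subalgebra generated by $[\ft,\fl]$ is an ideal; it is the ideal generated by $\ft$. By the Mautner phenomenon, a $T$-invariant vector in a unitary representation of $L$ is invariant under the corresponding normal subgroup. We also use Furstenberg's lemma: a probability measure on a projective space that is invariant under a linear action of $T$ is supported on fixed points \cite[\S3.2]{Zim84}.

\section{First cohomology}

\subsection{Preparatory lemmas}

Let $(\theta,\KK)$ be a unitary representation of $\G$, and let $(\tau,F)$ be a complex finite-dimensional representation of $G$. A cocycle $z:\G\to\KK\otimes F$ defines an affine action
\[
\gamma\cdot v=(\theta\otimes\tau)(\gamma)v+z(\gamma),
\]
and $z$ is a coboundary if and only if this action has a fixed point. Consider the spaces of measurable maps, modulo null sets,
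\begin{align*}
\FF&=\{f:G\to\KK\otimes F\mid f(\gamma x)=\gamma\cdot f(x)\},\\
\VV&=\{u:G\to\KK\mid u(\gamma x)=\theta(\gamma)u(x)\}.
\end{align*}
The group $G$ acts on both by right translation. For $u\in\VV$, the pointwise norm $|u|$ is a function on $\G\backslash G$, and $U=\Ind_\G^G\KK$ is the subspace where it is square-integrable. We identify the difference of $f,f'\in\FF$ with the map
\[
x\mapsto\tau(x)^{-1}\bigl(f(x)-f'(x)\bigr).
\]
This makes $\FF$ an affine space over $\VV\otimes F$, and the linear part of the $G$-action is the tensor product action. A $G$-fixed element of $\FF$ is almost everywhere constant, and its value is fixed by $\G$. Our goal is therefore to find a $G$-fixed point in $\FF$.

Take the origin $f_0(x)=z(\gamma(x))$, and set $b(g)=gf_0-f_0$.

\begin{lemma}\label{integrable}
For each $g\in G$, the function $\log(1+|b(g)|)$ is integrable. If $F$ is trivial, then $b$ is a continuous cocycle with values in $U$.
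\end{lemma}

\begin{proof}
For $x\in\mathcal D$ we have $b(g)(x)=\tau(x)^{-1}z(\gamma(xg))$. The cocycle identity gives $|z(\gamma)|\leq e^{C|\gamma|}$, and also $\norm{\tau(x)^{-1}}\leq e^{Cr(x)}$. So the first claim follows from \eqref{length}. If $F$ is trivial, then $|z(\gamma)|\leq C|\gamma|$. Translation is continuous in measure, so \eqref{length} and dominated convergence give the second claim.
\end{proof}

The following is the one-parameter equation to which we will reduce.

\begin{lemma}\label{oneparam}
Let $a\in G$ and $0<\lambda<1$. If $w\in\VV$ and $\log(1+|w|)$ is integrable, then $u=\lambda\,au+w$ has exactly one solution $u\in\VV$.
\end{lemma}

\begin{proof}
By the Borel--Cantelli lemma, $|w(xa^n)|$ grows subexponentially for almost every $x$. Thus $\sum_{n\geq0}\lambda^na^nw$ converges almost everywhere to a solution. If $u=\lambda\,au$, then $|u|$ and $\lambda|u|$ have the same distribution on the probability space $\G\backslash G$, so $u=0$.
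\end{proof}

The next proposition is our form of the higher-rank trick. It should be compared with \cite[Proposition 5.2]{Ram11}.

\begin{proposition}\label{trick}
Let $F=F_i\otimes F'$, where $F_i$ is a non-trivial irreducible representation of $G_i$ and $F'$ is a representation of $G_i'$. Then $G_i'$ has a fixed point in $\FF$, and $(\VV\otimes F)^{G_i}=0$.
\end{proposition}

\begin{proof}
There are $a\in G_i$ and $0\neq\ell\in F_i^*$ with $\ell\circ a=\lambda\ell$ for some $0<\lambda<1$. The translates of $\ell$ span $F_i^*$. Hence we can choose a basis $\ell_1,\dots,\ell_m$ of $F_i^*$ and conjugates $a_1,\dots,a_m$ of $a$ with $\ell_k\circ a_k=\lambda\ell_k$.

Use $f_0$ to identify $\FF$ with $\VV\otimes F$. The coordinate map $\ell_k:\FF\to\VV\otimes F'$ carries the action of $\langle a_k\rangle\times G_i'$ to an affine action, in which $a_k$ acts by
\[
u\mapsto\lambda\,a_ku+\ell_k(b(a_k)).
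\]
By Lemmas \ref{integrable} and \ref{oneparam}, applied in each coordinate of $F'$, this map has a unique fixed point $u_k$. Since $G_i'$ commutes with $a_k$, it fixes $u_k$. So the point of $\FF$ with coordinates $u_1,\dots,u_m$ is fixed by $G_i'$.

If $u\in\VV\otimes F$ is $G_i$-invariant, then $\ell_k(u)=\lambda\,a_k\ell_k(u)$ for every $k$, and $u=0$ by uniqueness.
\end{proof}

\subsection{Irreducible case}

\begin{theorem}\label{irreda}
If $U=\Ind_\G^G\KK$ satisfies \textup{(a)} and \textup{(b)} and $F$ is irreducible, then $H^1(\G,\KK\otimes F)=0$.
\end{theorem}

\begin{proof}
Write $F=F_1\otimes\dots\otimes F_d$, and suppose first that some $F_i$ is non-trivial. Proposition \ref{trick} gives a point $f\in\FF$ fixed by $G_i'$. What remains is the cocycle
\[
G_i\ni g\longmapsto gf-f\in(\VV\otimes F)^{G_i'}.
\]
If a second factor $F_j$ is non-trivial, this space is zero by Proposition \ref{trick}, and $f$ is fixed by $G$.

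Otherwise the cocycle takes values in $\VV^{G_i'}\otimes F_i$. Since $G_i'$ is ergodic on $\G\backslash G$, every element of $\VV^{G_i'}$ has constant pointwise norm. So $\VV^{G_i'}=U^{G_i'}$, and convergence in measure on this space is convergence in norm. The cocycle is therefore continuous. If $G_i$ has property (T), it is a coboundary by Theorem \ref{fh}. If not, $G_i$ acts trivially on $U^{G_i'}$ by (b), and it is a coboundary by Whitehead's lemma. In both cases, correcting $f$ by an element of $U^{G_i'}\otimes F_i$ gives a $G$-fixed point.

Now let $F$ be trivial, so that $b$ defines a continuous affine isometric action on $U$. There is a $G$-invariant decomposition
\[
U=U^G\oplus U_1\oplus\dots\oplus U_d,\qquad U_i^{G_i}=0.
\]
The component of $b$ in $U^G$ is a homomorphism, hence zero. On $U_i$, averaging the affine action over the measure $\mu_i$ on $G_i$ from Section \ref{gaps} gives a strict contraction, by (a). Its unique fixed point is fixed by $G_i'$. The $G_i'$-fixed points form a $G_i$-invariant affine space over $U_i^{G_i'}$. Either $G_i$ has property (T), or this space is a single point by (b). So it contains a $G$-fixed point.
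\end{proof}

\subsection{Proof of Theorem \ref{a}}

\begin{proof}
We may assume that $F$ is complex and irreducible. A cocycle with values in $\HH_\UU\otimes F$ takes its values in $\KK\otimes F$ for some separable invariant subspace $\KK\subset\HH_\UU$. The representation $\KK$ is weakly contained in $\HH$. By continuity of induction \cite[Theorem F.3.5]{BHV08}, $\Ind\KK$ is weakly contained in $\Ind\HH$.

Under weak containment, the spectrum of $\mu_i$ can only shrink, so $\Ind\KK$ satisfies (a). Given (a), the powers $\mu_j^n$ converge in norm to the projection onto the $G_j$-invariant vectors. Condition (b) for $G_i$ then says that
\[
\Bigl\|(1-\mu_i)\prod_{j\neq i}\mu_j^n\Bigr\|\longrightarrow0,
\]
and this too passes to weakly contained representations. Theorem \ref{irreda} now applies.
\end{proof}

\section{Spectral gap}

We first prove a stable gap for the simple factors of a Levi subgroup of $L$, and then transfer it to the groups $G_i$.

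\subsection{Preparatory lemmas}

The first lemma lets us avoid congruence assumptions.

\begin{lemma}\label{cover}
Let $X'\to X$ be an equivariant finite covering between finite-volume homogeneous spaces of a connected Lie group, and let $T$ be a normal simple subgroup. If $T$ has no almost invariant vectors in $L^2_0(X)$, then it has none in $L^2_0(X')$.
\end{lemma}

\begin{proof}
Let $m$ be the degree. View functions on $X'$ as sections of a Hermitian bundle of rank $m$ over the probability space $X$. Suppose that $f_n^0,\dots,f_n^m$ are orthonormal for each $n$, and asymptotically $T$-invariant as $n\to\infty$. For any fixed linear combination $f_n$ of them, the pointwise norms $|f_n|\in L^2(X)$ are asymptotically invariant. Hence $|f_n|-\norm{f_n}\to0$ in $L^2(X)$. By polarization, the Gram matrix of $f_n^0(x),\dots,f_n^m(x)$ tends to the identity in $L^1(X)$. This is impossible, because that matrix is singular at every $x$.

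So $1$ is an isolated point of the spectrum of $\mu$ on $L^2(X')$, of finite multiplicity. In particular $T$ has finitely many ergodic components. The connected ambient group preserves each of them and is transitive, so there is only one.
\end{proof}

\begin{lemma}\label{compact}
Let $J$ be a center-free product of at least two simple groups, and let $\widetilde\Delta$ be the preimage of an irreducible lattice in the universal cover $\widetilde J$. Let $\kappa:\widetilde\Delta\to K$ be a homomorphism to a compact Lie group, and $\theta$ a unitary representation of $K$. Then every simple factor $T$ of $\widetilde J$ has a stable gap on $\Ind_{\widetilde\Delta}^{\widetilde J}(\theta\circ\kappa)$.
\end{lemma}

\begin{proof}
Passing to a finite-index subgroup $\Delta_1\subset\widetilde\Delta$ only enlarges the induced representation. We may thus assume that $K$ is connected and that $\kappa(\Delta_1)$ is dense. It suffices to treat $L^2(X')$, where $X'=(\widetilde J\times K)/\Delta_1$.

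By Theorem \ref{margulis}(3), $K$ is semisimple. Central elements of $\Delta_1$ map to the finite center of $K$. So the center of $\widetilde J$ acts on $X'$ through a finite group, and $X'$ is a finite cover of $X=(J\times\Ad K)/\Delta_1$. Apply Theorem \ref{margulis}(2) to $\Ad\circ\kappa$. After shrinking $\Delta_1$, it exhibits $X$ as an equivariant quotient of a finite cover of the arithmetic quotient $\widehat J/\mathbf J(\mathcal O)$. Theorem \ref{clozel} and two applications of Lemma \ref{cover} show that $T$ has a spectral gap on $L^2(X')$. The gap is stable because the center acts through a finite group.
\end{proof}

\begin{remark*}
For non-congruence lattices in $\mathrm{PSL}(2,\RR)^d$ and trivial $K$, the spectral gap is due to Kelmer and Sarnak \cite{KS09}, with quantitative bounds.
\end{remark*}

The next lemma is in the spirit of \cite{HM79,BG15}.

\begin{lemma}\label{nilpotent}
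Let a simple group $T$ act on a simply connected nilpotent Lie group $N$ whose Lie algebra is generated by $[\ft,\fn]$. A unitary representation of $T\ltimes N$ without $N$-invariant vectors has no almost $T$-invariant vectors.
\end{lemma}

\begin{proof}
Let $\theta$ be an irreducible representation that is non-trivial on $N$. Dividing $\fn$ by the kernel of the derived representation, assume that $\fn$ acts faithfully. Let $\fz$ be the last term of the ascending central series of $\fn$ on which $T$ acts trivially (possibly $\fz=0$). Choose a non-trivial irreducible $T$-submodule $W$ of the next term, so that $[\fn,W]\subset\fz$. The centralizer of $\fz$ in $\ft\ltimes\fn$ is an ideal containing $\ft$, so it is everything. Hence $\fz$ acts by scalars, and $W$ acts on $\theta\otimes\bar\theta$ as a vector group.

We claim that $W$ has no invariant vector in $\theta\otimes\bar\theta$. Such a vector is a Hilbert--Schmidt operator commuting with the connected nilpotent normal subgroup $\exp(W+\fz)$. That subgroup then has a finite-dimensional subrepresentation in $\theta$, and hence an eigenvector. Its eigencharacters form a countable set, which is permuted by the connected group $T\ltimes N$, so each is fixed. An eigenspace is therefore the whole space, and its character vanishes on $W=[\ft,W]$. This contradicts faithfulness.

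By the claim, the spectral theorem gives a $T$-equivariant projection-valued measure on $\mathbb P(W^*)$ for $\theta\otimes\bar\theta$. If the lemma failed, there would be asymptotically $T$-invariant unit vectors $v_n$ in a sequence of such representations $\theta_n$. Along a subsequence the modules $W$ are isomorphic. The spectral measures of $v_n\otimes\bar v_n$ then accumulate at a $T$-invariant probability measure on $\mathbb P(W^*)$, contrary to Furstenberg's lemma.
\end{proof}

\begin{lemma}\label{diagonal}
Let $U$ be a unitary representation of $T\times T'$, with $T$ simple and $T'$ connected semisimple. Suppose that $U^T=0$ and that $T$ has a stable gap on $U$. If $S$ is simple and a homomorphism $S\to T\times T'$ has non-trivial projection to $T$, then $S$ has no almost invariant vectors in $U$.
\end{lemma}

\begin{proof}
Otherwise there are asymptotically $S$-invariant unit vectors $v_n$ in irreducible representations $\theta_n\otimes\theta_n'$ of $T\times T'$, with $\theta_n$ weakly contained in $U|_T$. View $v_n$ as a Hilbert--Schmidt operator. By the Powers--St\o rmer inequality, the unit vectors $(v_nv_n^*)^{1/2}\in\theta_n\otimes\bar\theta_n$ are asymptotically invariant under the image of $S$ in $\Ad T$.

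But $\bigoplus_n\theta_n\otimes\bar\theta_n$ is a representation of $\Ad T$ that is weakly contained in $U\otimes\bar U$. It has no almost invariant vectors, so it has a tempered tensor power by Theorem \ref{cowling}. This is a contradiction, since the image of $S$ is closed and non-amenable.
\end{proof}

\subsection{Simple factors of a Levi subgroup}

Passing to universal covers, we assume that $L$ is simply connected. Passing to a finite-index subgroup of $\Sigma$, which enlarges $L^2(L/\Sigma)$, we assume that the image of $\Sigma$ in $L/R$ is $\prod\Delta_a$. The product of the non-compact factors of a Levi subgroup is then $\prod\widetilde J_a$.

\begin{proposition}\label{levi}
Let $J$ be a block that is not locally isomorphic to $\SO(n,1)$ or $\SU(n,1)$. Then every simple factor $T$ of $\widetilde J$ has a stable gap on $L^2(L/\Sigma)$.
\end{proposition}

\begin{proof}
If $J$ is simple, it has property (T) and we are done. So let $\widetilde J=T\times T'$ with $T'$ non-trivial. Let $\fr$ be the Lie algebra of $R$, and $\fn$ the subalgebra generated by $[\ft,\fr]$. It lies in the nilradical, and it is an ideal because $\fl=\ft\oplus\fl^T\oplus[\ft,\fr]$. Let $N$ be the corresponding normal subgroup.

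Lemma \ref{nilpotent} applies to the orthogonal complement of the $N$-invariant functions, and also to its tensor product with any representation of $T$. It remains to treat the $N$-invariant functions, which form $L^2(L/D)$ with $D=\overline{N\Sigma}$.

The space $L/D$ fibers over $\prod J_a/\Delta_a$, with compact fiber $Y=R\Sigma/D$. Let $\widetilde\Delta\subset\widetilde J$ be the preimage of the lattice in $J$. It acts on $Y$, say by $\delta\mapsto\delta_Y$. As a representation of $\widetilde J$, the space $L^2(L/D)$ is a multiple of $\Ind_{\widetilde\Delta}^{\widetilde J}L^2(Y)$.

The vector fields coming from $\fr/\fn$ span the tangent spaces of $Y$, and $T$ acts trivially on $\fr/\fn$. So $\delta_Y$ transforms these fields by $\Ad\delta'$, where $\delta'$ is the projection of $\delta$ to $T'$. Let
\[
A=\overline{\{(\delta',\delta_Y)\mid\delta\in\widetilde\Delta\}}\subset T'\times\mathrm{Homeo}(Y).
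\]
When $\delta'$ stays in a compact set, the maps $\delta_Y^{\pm1}$ are uniformly Lipschitz. By the Arzel\`a--Ascoli theorem, $A\to T'$ is proper. Its image is dense by irreducibility, so it is onto. Its kernel $K$ is compact and commutes with the locally transitive action of the identity component of $R$, so $K$ consists of diffeomorphisms. Thus $K$ is a Lie group, and so is $A$ \cite{MZ55}.

Since $T'$ is simply connected and semisimple, the extension splits. Since it has no compact factors, it acts trivially on $K$. Therefore $A=T'\times K$, and
\[
\delta_Y=\phi(\delta')\,\kappa(\delta),
\]
where $\phi$ is a measure-preserving action of $T'$ that commutes with $K$, and $\kappa:\widetilde\Delta\to K$ is a homomorphism. Multiplying an equivariant function on $\widetilde J$ by $\phi(x')^{-1}$ at the point $x$ commutes with translation by $T$. So, as a representation of $T$, $\Ind L^2(Y)$ is equivalent to the representation induced from $\kappa$ alone. Lemma \ref{compact} finishes the proof.
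\end{proof}

\subsection{Proof of Theorem \ref{b}}

\begin{proof}
By Malcev's theorem, we may choose the Levi subgroup so that the image of (the universal cover of) $G$ lies in $\prod\widetilde J_a$.

We begin with (a). A non-trivial homomorphism from $G$ to a group locally isomorphic to $\SO(n,1)$ or $\SU(n,1)$ factors through a single $G_i$, for reasons of rank, and this $G_i$ does not have property (T). By hypothesis, $G$ therefore maps trivially to all such blocks. Fix $i$, and let $T_1,\dots,T_m$ be the simple factors of $\prod\widetilde J_a$ to which $G_i$ projects non-trivially. Each has a stable gap, by Proposition \ref{levi}. Decompose
\[
L^2(L/\Sigma)=U_0\oplus U_1\oplus\dots\oplus U_m
\]
under the Levi subgroup, so that all the $T_k$ act trivially on $U_0$ and $U_k^{T_k}=0$ for $k\geq1$. Then $G_i$ acts trivially on $U_0$, and by Lemma \ref{diagonal} it has no almost invariant vectors in the other summands.

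For (b), suppose that $G_i$ does not have property (T). Let $Q$ be the normal subgroup of $L$ generated by the image of $G_i'$. By Section \ref{mautner}, the $G_i'$-invariant functions are functions on $L/D$, where now $D=\overline{Q\Sigma}$. We show that $G$ acts trivially on $L/D$.

The image of $D$ in $L/R$ is closed, because $R/(R\cap\Sigma)$ is compact. Let $J$ be a block to which $G$ maps non-trivially. By hypothesis, $G_i'$ also maps non-trivially to $J$. So the image of $D$ contains a simple factor of $J$ and an irreducible lattice of $J$, and hence contains $J$.

Consequently the Lie algebra $\mathfrak d$ of $D$ contains a simple subalgebra $\ft$ lifting any given simple factor of $J$. By Malcev's theorem, $\ft$ is conjugate to the Lie algebra of the corresponding factor of $\widetilde J$. Let $\mathfrak q$ be the ideal of $\fl$ generated by $\ft$; it is spanned by the conjugates of $\ft$. The map $xD\mapsto\Ad(x)\mathfrak d$ carries the invariant probability measure on $L/D$ to a Grassmannian. By Furstenberg's lemma, every conjugate of $\ft$ normalizes $\mathfrak d$, and hence so does $\mathfrak q$. It follows that
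\[
\mathfrak d\supset[\ft,\mathfrak q]\supset[\ft,[\ft,\fl]]=[\ft,\fl],
\]
and so $\mathfrak d\supset\mathfrak q$. Thus $D$ contains a normal subgroup of $L$ that contains $\widetilde J$, and $\widetilde J$ acts trivially on $L/D$. The image of $G$ lies in the product of these groups $\widetilde J$, which proves (b).
\end{proof}

\section{From cohomology to conjugacy}

In this section we assume the hypotheses of Theorem \ref{c}. Let $W^s$ be the Sobolev space of vector fields of order $s$, with norm $\norm{\cdot}_s$, so that $W^0=L^2(M)\otimes\fh$. Fix a finite symmetric generating set $\Gen$ of $\G$. A \emph{cochain} is a family $\omega=(\omega_\gamma)_{\gamma\in\Gen}$ of vector fields, and the coboundary of a vector field $\eta$ is
\[
(\di\eta)_\gamma=\gamma_*\eta-\eta.
\]
For a word $w=\gamma_1\cdots\gamma_l$ in $\Gen$, put $\omega(w)=\sum_i(\gamma_1\cdots\gamma_{i-1})_*\omega_{\gamma_i}$. A \emph{relation} is a word representing the identity, and $\omega$ defines a cocycle exactly when $\omega(w)=0$ for all relations. For a finite set $\mathcal R$ of relations, write $\di_{\mathcal R}\omega=(\omega(w))_{w\in\mathcal R}$. Then $\di_{\mathcal R}\di=0$.

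\subsection{Preparatory lemmas}

The first lemma is a standard use of ultrapowers; compare \cite{BS25}.

\begin{lemma}\label{ultra}
The operator $\di$ has closed range on $W^0$. There are a finite set $\mathcal R$ of relations and a constant $C$ such that every $L^2$ cochain $\omega$ is within distance $C\norm{\di_{\mathcal R}\omega}_0$ of this range.
\end{lemma}

\begin{proof}
We claim that, for some $\mathcal R$ and $C$, every $\omega$ admits $\eta$ with
\[
\norm{\eta}_0\leq C\norm{\omega}_0\quad\textrm{and}\quad\norm{\omega-\di\eta}_0\leq\tfrac12\norm{\omega}_0+C\norm{\di_{\mathcal R}\omega}_0.
\]
If not, take counterexamples $\omega_n$ of norm one for $C=n$ and for sets $\mathcal R_n$ exhausting the relations. The choice $\eta=0$ shows that $\norm{\di_{\mathcal R_n}\omega_n}_0\leq1/n$. So $(\omega_n)$ defines a cocycle in the ultrapower. By hypothesis there is a bounded sequence $\eta_n$ with $\omega_n-\di\eta_n\to0$ along $\UU$, a contradiction.

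Iterating the claim gives cochains $\omega^{(j)}$, differing from $\omega$ by coboundaries, with
\[
\norm{\omega^{(j)}}_0\leq2^{-j}\norm{\omega}_0+2C\norm{\di_{\mathcal R}\omega}_0.
\]
This proves the distance bound. If $\di_{\mathcal R}\omega=0$, the successive vector fields $\eta$ are summable. So the range of $\di$ is $\ker\di_{\mathcal R}$, which is closed.
\end{proof}

Let $\fh_c\subset\fh$ be the subspace of vectors with bounded $\G$-orbit. By complete reducibility it has an invariant complement $\fh_n$. Choose an inner product that makes the two orthogonal and is $\G$-invariant on $\fh_c$. We write $\xi=\xi_c+\xi_n$ for the dual decomposition of $\xi\in\fh^*$, and $\gamma v$, $\gamma\xi$ for the linear actions.

\begin{lemma}\label{expand}
There is a list $g_1,\dots,g_m\in\G$, invariant under inversion, such that for every $v$ in $\fh_n$ or in $\fh_n^*$, we have $|g_jv|\geq4|v|$ for all but at most $m/10$ indices $j$.
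\end{lemma}

\begin{proof}
We may assume that $E=\fh_n\oplus\fh_n^*$ is non-zero. Let $\G_0$ be a finite-index subgroup whose image has connected Zariski closure, and split $E=\bigoplus E_a$ into $\G_0$-irreducible subspaces. On each of them $\G_0$ is unbounded and has determinant one.

There is a sequence $b_n\in\G_0$ whose norms tend to infinity on every $E_a$. Indeed, suppose this is achieved on some summands, and that the sequence is bounded on another one. Then multiply it by a sequence that diverges on the new summand sufficiently slowly. Since determinants are one, the norms of $b_n^{-1}$ also diverge. Along a subsequence, the normalized restrictions of $b_n^{\pm1}$ to $E_a$ converge to non-zero maps, with kernels $E_a^\pm\neq E_a$.

Let $q=10\dim E$. Choose $h_1,\dots,h_q\in\G_0$ successively so that, for each $a$ and each sign, $h_jE_a^\pm$ contains no non-zero intersection of earlier subspaces $h_lE_a^\pm$. By irreducibility, each requirement excludes a proper Zariski closed subset, so the choice is possible. A non-zero vector of $E_a$ then lies in at most $\dim E$ of the subspaces $h_jE_a^+$, and likewise for $E_a^-$.

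Given a unit vector $v\in E$, consider one of its non-zero components. For all but $2\dim E$ of the $2q$ pairs $(j,\pm)$, we get $|h_jb_n^{\pm1}h_j^{-1}v'|\to\infty$, uniformly for $v'$ near $v$. By compactness of the sphere, the list of elements $h_jb_n^{\pm1}h_j^{-1}$ works for large $n$.
\end{proof}

For fixed $v\in\fh$ and $\xi\in\fh^*$, it follows that each of the following fails for at most $m/10$ indices:
\begin{equation}\label{most}
|g_jv|\geq|v|;\qquad|g_j^{-1}\xi|\geq|\xi|;\qquad|g_j\xi|\geq2|\xi|\quad\textrm{provided }|\xi_c|\leq|\xi_n|.
\end{equation}

\subsection{A tame splitting}

\begin{theorem}\label{split}
There is a linear operator $\PP$ from cochains to vector fields such that
\[
\norm{\PP\omega}_s\leq C_s\norm{\omega}_s\quad\textrm{for all }s\geq0,\qquad\norm{\omega-\di\PP\omega}_0\leq C\norm{\di_{\mathcal R}\omega}_0.
\]
\end{theorem}

\begin{remark*}
We recover $\eta$ from $\di\eta$ separately in two regions of $T^*M=M\times\fh^*$. Where $\xi_c\neq0$, we use a differential operator that commutes with $\G$. Near $\xi_c=0$, we use Lemma \ref{expand}. Expansion of covectors was used by DeWitt and Dolgopyat \cite{DD25} to bound essential spectral radii of random walk operators, and the second step is related to their argument.
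\end{remark*}

\begin{proof}
We work with complex vector fields and take the real part of $\PP$ at the end. We use the classical pseudodifferential calculus \cite[\S18.1]{Hor85}, and in particular two facts. The essential norm on $L^2$ of a matrix of operators of order zero is at most the supremum of the norm of its principal symbol. If $A$ has principal symbol $a(\xi)$, then $\pi(\gamma)A\pi(\gamma)^{-1}$ has principal symbol $a(\gamma^{-1}\xi)$.

Let $\PP_0$ be the bounded operator on $L^2$ cochains that inverts $\di$ from its range to $(\ker\di)^\perp$, and vanishes on the orthogonal complement of the range.

\emph{The isometric directions.} Choose a smooth function $\beta:\fh^*\setminus\{0\}\to[0,1]$, homogeneous of degree zero, that vanishes near $\{\xi_c=0\}$ and equals $1$ near $\{|\xi_c|\geq|\xi_n|\}$. Let $B$ be an operator with principal symbol $\beta$ that is microlocally smoothing near $\{\xi_c=0\}$. We claim that $B\PP_0$ is bounded on every $W^s$, $s\geq0$.

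Let $\Box=1-\sum Z_l^2$, where $(Z_l)$ is an orthonormal basis of $\fh_c$, acting componentwise on $L^2(M)\otimes\fh$. It commutes with $\pi(\G)$. The inverse of its Friedrichs extension is thus a bounded self-adjoint operator commuting with $\di$, and hence with $\PP_0$. So $\Box^k\PP_0\omega=\PP_0\Box^k\omega$ for smooth $\omega$, in the sense of distributions. Since $\Box$ is elliptic where $\xi_c\neq0$, we can write $B=B_k\Box^k+R_k$, with $B_k$ of order $-2k$ and $R_k$ smoothing. This gives $\norm{B\PP_0\omega}_{2k}\leq C_k\norm{\omega}_{2k}$, and the claim follows by interpolation.

\emph{The expanding directions.} Let $\chi:\RR\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Set
\[
\chi_j(\xi)=\chi\left(\frac{|g_j\xi|}{|\xi|}\right),\qquad Q(\xi)=\sum_{j=1}^m\chi_j(\xi)^2\,\sigma(g_j)^*\sigma(g_j).
\]
By the first and third statements in \eqref{most}, $Q\geq4m/5$ on the support of $1-\beta$. So the symbols $p_j=(1-\beta)\chi_jQ^{-1}\sigma(g_j)^*$ are well defined, and
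\begin{equation}\label{symbols}
\sum_jp_j\chi_j\sigma(g_j)=1-\beta,\qquad\sum_jp_jp_j^*=(1-\beta)^2Q^{-1}\leq\frac5{4m}.
\end{equation}
Take operators $P_j$ and $X_j$ of order zero with principal symbols $p_j$ and $\chi_j$, and put $A_j=P_jX_j\sigma(g_j)$. By \eqref{symbols}, $E=1-B-\sum A_j$ has order $-1$. Define
\[
\TT=E+\sum_jA_j(g_j^{-1})_*=E+\sum_jP_jX_j\pi(g_j)^{-1}.
\]
Writing $g_j^{-1}$ as a word in $\Gen$, we have $\eta-(g_j^{-1})_*\eta=D_j\di\eta$ for an operator $D_j$ that is bounded on every $W^s$. Therefore
\begin{equation}\label{identity}
(1-\TT)\eta=B\eta+\sum_jA_jD_j\,\di\eta.
\end{equation}

We now bound the essential norm of $\TT$ on $W^s$ for $s\geq0$. Use the norm $\norm{\Theta^s\eta}_0$, where $\Theta$ is the square root of one plus the Laplacian, with principal symbol $|\xi|$. Modulo compact operators,
\[
\Theta^s\TT\Theta^{-s}=\sum_jP_j\,\pi(g_j)^{-1}\,Y_j,\qquad Y_j=\pi(g_j)\Theta^sX_j\pi(g_j)^{-1}\Theta^{-s}.
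\]
The operator $Y_j$ has order zero and principal symbol
\[
y_j(\xi)=\chi\left(\frac{|\xi|}{|g_j^{-1}\xi|}\right)\left(\frac{|g_j^{-1}\xi|}{|\xi|}\right)^s.
\]
This vanishes unless $|g_j^{-1}\xi|<|\xi|$. Hence $0\leq y_j\leq1$, and $\sum y_j^2\leq m/10$ by the second statement in \eqref{most}. Our operator is the product of the row $(P_j)$, a unitary diagonal matrix, and the column $(Y_j)$. By \eqref{symbols}, its essential norm is at most
\[
\sqrt{\frac5{4m}\cdot\frac m{10}}<1.
\]

\emph{Conclusion.} Write $\TT=\TT_0+E_0$, where $E_0$ is smoothing and $\TT_0$ has norm less than one on $W^0$. On each $W^s$, the operator $1-\TT_0$ is Fredholm of index zero. It is injective because it is injective on $W^0$, so it is invertible. Thus
\[
\PP=(1-\TT_0)^{-1}\Bigl((B+E_0)\PP_0+\sum_jA_jD_j\Bigr)
\]
is bounded on every $W^s$, $s\geq0$. If $\eta\in W^0$ is orthogonal to $\ker\di$, then $\eta=\PP_0\di\eta$, and \eqref{identity} gives $\PP\di\eta=\eta$. So the $L^2$-bounded operator $1-\di\PP$ vanishes on the range of $\di$, and the second estimate follows from Lemma \ref{ultra}.
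\end{proof}

\begin{remark*}
Theorem \ref{split} also holds on a quotient $K\backslash M$. Choose the inner product on $\fh$ to be invariant under the linear part of $K$. Vectors tangent to $K$-orbits are values of $\G$-invariant vector fields, so they lie in $\fh_c$, and their orthogonal complement is a $\G$-invariant distribution. Vector fields on $K\backslash M$ are the $K$-invariant fields tangent to this distribution. The orthogonal projection onto these fields commutes with $\G$ and is bounded on every $W^s$, and we compose $\PP$ with it.
\end{remark*}

\subsection{Proof of Theorem \ref{c}}

The rest of the argument uses only the conclusion of Theorem \ref{split}, so $M$ may now also denote a quotient. For a vector field $u$, let $\Phi_u(x)=\exp_xu(x)$. The following standard estimates are proved in Appendix \ref{appendix}.

\begin{lemma}\label{compose}
Fix a diffeomorphism $\psi$. Let $u,v$ be smooth vector fields with $e=\norm{u}_{C^1}+\norm{v}_{C^1}$ sufficiently small. Then each of $\Phi_u\Phi_v$, $\Phi_u^{-1}$ and $\psi\Phi_u\psi^{-1}$ has the form $\Phi_w$, where $w$ is within $Ce^2$ in $C^0$ of $u+v$, $-u$ and $\psi_*u$, respectively. Moreover $\norm{w}_{C^1}\leq Ce$, and $\norm{w}_s\leq C_s(\norm{u}_s+\norm{v}_s)$ for all integers $s\geq1$.
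\end{lemma}

\begin{proof}[Proof of Theorem \ref{c}]
Let $k=\lfloor\frac12\dim M\rfloor+2$, so that $W^k\subset C^1$. Write a perturbation as $\rho'(\gamma)=\Phi_{\omega_\gamma}\rho(\gamma)$ for $\gamma\in\Gen$, with $\norm{\omega}_k$ small. Both actions satisfy the relations in $\mathcal R$, so Lemma \ref{compose} gives $\norm{\di_{\mathcal R}\omega}_0\leq C\norm{\omega}_k^2$.

Put $\eta=\PP\omega$, and let $\omega'$ be the cochain of the action $\Phi_\eta\rho'\Phi_\eta^{-1}$. By Lemma \ref{compose}, it is within $C\norm{\omega}_k^2$ of $\omega-\di\eta$ in $C^0$. Together with Theorem \ref{split}, the lemma therefore gives
\begin{equation}\label{step}
\norm{\omega'}_0\leq C\norm{\omega}_k^2,\qquad\norm{\omega'}_s\leq C_s\norm{\omega}_s.
\end{equation}

We iterate, starting from $\omega_0=\omega$ with $\norm{\omega_0}_{4k}\leq1$, and put $\epsilon_n=\norm{\omega_n}_k$. Interpolation and \eqref{step} give a constant $A\geq1$ with
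\[
\epsilon_{n+1}\leq C\norm{\omega_{n+1}}_0^{3/4}\norm{\omega_{n+1}}_{4k}^{1/4}\leq A^{n+1}\epsilon_n^{3/2}.
\]
The numbers $t_n=A^{2n+6}\epsilon_n$ satisfy $t_{n+1}\leq t_n^{3/2}$. So if $\epsilon_0$ is small enough, the iteration never stops, and $\epsilon_n\leq t_0^{(3/2)^n}$. For every $s$, the fields $\eta_n=\PP\omega_n$ then satisfy
\[
\norm{\eta_n}_s\leq C_s'\norm{\omega_n}_0^{1/2}\norm{\omega_n}_{2s}^{1/2}\leq C_s'\,\epsilon_n^{1/2}\,C_{2s}^{n/2}\,\norm{\omega_0}_{2s}^{1/2},
\]
which is summable in $n$.

Let $h_0$ be the identity and $h_{n+1}=\Phi_{\eta_n}h_n$. Embedding $M$ in a Euclidean space, the chain rule gives
\[
\norm{h_{n+1}-h_n}_{C^l}\leq C\norm{\eta_n}_{C^l}(1+\norm{h_n}_{C^l}),
\]
where $C$ depends only on $l$ and on a bound for $\norm{h_n}_{C^{l-1}}$. By induction on $l$, the maps $h_n$ converge in $C^\infty$. The limit $h$ is $C^1$-close to the identity, so it is a diffeomorphism, and $h\rho'h^{-1}=\rho$ because $\omega_n\to0$. The same bounds show that $h$ tends to the identity in $C^\infty$ as $\omega_0\to0$ in $C^\infty$.
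\end{proof}

\section{Proofs of Theorems \ref{one} and \ref{two}}\label{final}

\begin{proof}[Proof of Theorem \ref{one}]
We verify the hypotheses of Theorem \ref{c}. Both can be checked on a finite-index subgroup, since restriction to such a subgroup is injective on $H^1$. By Theorem \ref{margulis}, we may therefore assume that $\G\subset\widehat G=G\times G_c$ and that $\sigma$ extends to $\widehat G$. By Zariski density the extension takes values in $\Aut(H)$, and the Zariski closure of $\sigma(\G)$ is semisimple.

Form the suspension $X=(\widehat G\times M)/\G$, in which $[x\gamma,y]=[x,\rho(\gamma)y]$. The formulas
\[
g[x,y]=[gx,y],\qquad h[x,y]=[x,\sigma(x)^{-1}(h)\,y]
\]
define a transitive, locally free action of $L=H\rtimes\widehat G$ that preserves a probability measure. So $X=L/\Sigma$ for a lattice $\Sigma$, which meets $H$ in $\Lambda$ and projects onto $\G$.

Let $\bar H$ be the product of the blocks of $M$, and $\bar\Lambda$ the image of $\Lambda$ in it. The linear part induces $\bar\sigma:\widehat G\to\Aut(\bar H)^0=\bar H$. The homomorphism
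\[
L\to\Ad G\times\bar H,\qquad(h,g)\mapsto(\Ad g,\bar h\,\bar\sigma(g)),
\]
in whose first coordinate $G_c$ is ignored, is onto and has amenable kernel. The image of $\Sigma$ contains $\bar\Lambda$ as a normal subgroup, and $\bar\Lambda$ has finite index in its normalizer in $\bar H$. So this image is commensurable with $\Ad\G\times\bar\Lambda$. The blocks of $X$ are thus $\Ad G$ and the blocks of $M$.

The map $G\to\Ad G$ does not factor through a single $G_i$. Let $J$ be a block of $M$, with $\Delta$ the image of $\Lambda$ and $\sigma_J$ the component of $\bar\sigma$. The action descends to $J/\Delta$. There $\rho(\gamma)$ differs from translation by $\sigma_J(\gamma)$ by a map commuting with $J$, that is, by an element of the finite group $N_J(\Delta)/\Delta$. So a finite-index subgroup of $\G$ acts by the translations $\sigma_J(\gamma)$. If $\sigma_J|_G$ were non-trivial and factored through a single $G_i$ without property (T), this would be a rank-one factor. Hence Theorem \ref{b} applies, and
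\[
L^2(X)=\Ind_\G^G\bigl(L^2(M)\otimes L^2(G_c)\bigr)
\]
satisfies (a) and (b).

The complexification of $\fh$ is a finite sum of representations $\kappa\otimes F$, with $\kappa$ an irreducible unitary representation of $G_c$ and $F$ a representation of $G$. Each $\kappa$ embeds in $L^2(G_c)$, so Theorem \ref{a} applies to $\HH=L^2(M)\otimes\kappa$. Summing gives $H^1(\G,L^2(M)_\UU\otimes\fh)=0$, and Theorem \ref{c} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{two}]
Let $\rho'$ be a small perturbation of the affine $G$-action $\rho$. By Theorem \ref{one}, we may conjugate it so that the two actions agree on $\G$. We show that they are then equal.

The infinitesimal generators of $\rho'$ define a smooth map $f:M\to\mathfrak g^*\otimes\fh$, which is equivariant for $\rho(\G)$. Its values have bounded $\G$-orbits. On the subspace of such vectors $\G$ preserves an inner product. By Borel density so does $G$, which therefore acts trivially there. So $f$ is a $\G$-invariant function with values in the $G$-fixed vectors. By the Howe--Moore theorem \cite{HM79}, a vector fixed by an irreducible lattice in a unitary representation of $G$ is fixed by $G$. Hence $f$ is equivariant for $\rho(G)$, which means that
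\[
\rho(g)\rho'(g')\rho(g)^{-1}=\rho'(gg'g^{-1})\qquad(g,g'\in G).
\]
Thus $\rho'(g)^{-1}\rho(g)$ commutes with $\rho'(G)$, and depends homomorphically on $g$. The kernel of this homomorphism is a closed normal subgroup containing $\G$, so it is all of $G$.
\end{proof}

\appendix

\section{Proof of Lemma \ref{compose}}\label{appendix}

In local coordinates, the three vector fields are given by formulas
\[
w(x)=\Psi\bigl(x,v(x),u(\Phi_vx)\bigr),\qquad w(\Phi_ux)=\Psi(x,u(x)),\qquad w(\psi x)=\Psi(x,u(x)).
\]
In each case $\Psi$ is smooth, vanishes when its vector arguments do, and has the stated linear part. Taylor's formula and the chain rule give the $C^0$ and $C^1$ bounds.

By repeated differentiation, each derivative of $w$ of order at most $s$ is a finite sum of terms
\[
b\cdot\prod_{i=1}^p(\partial^{\alpha_i}u_i)\circ\psi_i,\qquad p\geq1.
\]
Here $b$ is uniformly bounded, each $u_i$ is a component of $u$ or $v$, and the $\psi_i$ are diffeomorphisms with Jacobians bounded above and below. The numbers $a_i=\max(|\alpha_i|-1,0)$ have sum $a\leq s-1$. If $a=0$, the term has $L^2$ norm at most $C(\norm{u}_1+\norm{v}_1)$. Otherwise, the factors with $a_i=0$ are bounded, and the others satisfy the Gagliardo--Nirenberg inequality
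\[
\norm{\partial^{\alpha_i}u_i}_{L^{2a/a_i}}\leq C\,\norm{u_i}_{C^1}^{1-a_i/a}\,\norm{u_i}_{a+1}^{a_i/a}.
\]
H\"older's inequality bounds the term in $L^2$ by $C_s(\norm{u}_s+\norm{v}_s)$. \qed

\end{document}
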